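\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theo}{\bf Theorem}[section]
\newtheorem{propo}[theo]{\bf Proposition}
\newtheorem{lemma}[theo]{\bf Lemma}
\newtheorem{coro}[theo]{\bf Corollary}

\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\rE}{{\rm E}}
\newcommand{\Prob}{{\rm P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Freezing of random assignments]
{Freezing of random assignments in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the random assignment problem in any dimension $d\ge3$, we prove the
existence of the frozen phase predicted by Martin, M\'ezard and Rivoire.
Below a positive temperature the entropy is bounded, and at every
temperature a typical assignment is isolated. In particular, the second
best assignment differs from the best one in a positive fraction of its
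entries.

For any symmetric family of sets with exponential weights we give an
exponential bound on the expected number of near-optimal members, with an
exact formula for the rate. It shows that hypergraph matchings and clique
factors freeze as well.
\end{abstract}
\maketitle

\section{Introduction}\noindent
The random assignment problem in two dimensions is by now well understood.
Aldous \cite{A} established the limit $\zeta(2)$ for the minimal length.
Parisi's formula $1+1/4+\dots+1/n^2$, which motivated the exact expectations
of Eriksson, Eriksson and Sj\"ostrand \cite{EES}, was proved in \cite{LW}
and \cite{NPS}. Physicists have predicted that the problem changes
character completely in dimension three. Our purpose is to prove that it does.

Give each entry $u$ of the array $\{1,\dots,n\}^d$ an independent
exponentially distributed length $\xi_u$ of rate 1. An (axial)
{\em assignment} is a set $F$ of $n$ entries, no two of which agree in any
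coordinate. Its length is $\xi(F)=\sum_{u\in F}\xi_u$, and the
{\em distance} between two assignments is $|F-F'|$. Let $F^*$ be the
shortest assignment and $L$ its length. The natural unit of length is
$$\mu=(n!)^{-(d-1)/n}\sim (e/n)^{d-1},$$
for Frankston, Kahn, Narayanan and Park \cite{FKNP}, improving on Frieze and
Sorkin \cite{FS}, showed that $L$ is of order $n\mu$. We will study the
following statistics.
\begin{eqnarray*}
N(t)&=&\mbox{the number of assignments of length at most $L+t$}\\
Z_\beta&=&\textstyle\sum_F\exp(-\beta(\xi(F)-L)/\mu)
\end{eqnarray*}
Dividing the terms of the last sum by $Z_\beta$ gives the {\em Gibbs measure}
$G_\beta$ at temperature $1/\beta$, so that $G_\beta(F^*)=1/Z_\beta$. Its
entropy is $H_\beta=-\sum_F G_\beta(F)\log G_\beta(F)$.

For $d=2$, Aldous \cite{A} proved {\em asymptotic essential uniqueness}: all
assignments of length $(1+o(1))L$ lie within distance $o(n)$ of $F^*$. Shkrob
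\cite{S} has shown that the replica symmetric formula for the free energy
then holds at every temperature. For $d\ge3$, Martin, M\'ezard and Rivoire
\cite{MMR1,MMR2} used the nonrigorous cavity method to predict a
{\em frozen glass phase}. The entropy per entry should vanish at a positive
temperature, and the short assignments should be isolated points, far from
each other. We know of no earlier proof of either statement for $d=3$. Our
first theorem gives the order of $\log N(t)$ on all scales from $\mu$ to $L$.

\begin{theo}\label{th:count}
For all $d\ge3$, $n\ge2$ and $\tau\ge0$,
$$\rE(N(\tau\mu))\le e^{1000\tau}.$$
Conversely, if $0<\tau\le n$ and $\eps\ge\mu$, then
$\Prob(N(\tau\mu)\le e^{\eps\tau})\le 33\eps+e^{-\eps\tau}$.
\end{theo}

\noindent
The point is that the first bound does not depend on $n$. Freezing follows
by integration.

\begin{coro}\label{co:freeze}
Let $d\ge3$. If $\beta\ge2000$, then $\rE(Z_\beta)\le2$ and
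$\rE(H_\beta)\le3$ for all $n$. If $\beta\le1/200$, then
$\rE(H_\beta)\ge\rE(\log Z_\beta)\ge n/400$ for all large $n$.
\end{coro}

\noindent
Any subsequential limit of $\rE(\log Z_\beta)/n$ is therefore positive for
small $\beta$ and identically zero for large $\beta$, so there is a phase
transition.

Call $F$ {\em $(\delta,\tau)$-isolated} if every other assignment within
distance $\delta n$ of $F$ has length greater than $\xi(F)+\tau\mu$.

\begin{theo}\label{th:isolated}
Fix $d\ge3$ and $\beta>0$. There are $c,\delta>0$, depending only on $d$, and
$\delta_\beta>0$ such that, for any $\tau=o(n)$, the following statements hold
with probability tending to $1$.
\begin{itemize}
\item[(a)] The optimum $F^*$ is $(\delta,\tau)$-isolated.
\item[(b)] Any two assignments of length at most $L+c\mu\log n$ are at
distance more than $\delta n$.
\item[(c)] An assignment drawn from $G_\beta$ is
$(\delta_\beta,\tau)$-isolated.
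\end{itemize}
\end{theo}

\noindent
Thus essential uniqueness fails as badly as it can. There are many assignments
of length $(1+o(1))L$, and {\em every} one of them except $F^*$ is far from
$F^*$. By (c), a Metropolis chain that starts from $G_\beta$ and proposes to
change at most $\delta_\beta n$ entries at a time will, with probability
tending to 1, reject all of its first $e^{o(n)}$ proposals.

\subsection{Symmetric families}
The proofs use little about assignments beyond their symmetry. Let $\cF$ be a
finite family of at least two sets, each of size $\ell$, with union $\cE$. We
call $\cF$ {\em symmetric} if the permutations of $\cE$ that preserve $\cF$ act
transitively on the pairs $(F,u)$ with $u\in F\in\cF$. Give the elements
independent Exp(1) lengths, put
$$\mu=|\cF|^{-1/\ell},$$
and keep all the definitions above, with $\ell$ in place of $n$. Let $M_j$ be
the number of members at distance $j$ from a given member.

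\begin{theo}\label{th:symmetric}
For every symmetric family there is a number $h$ such that
$$\rE(N(t))\le e^{ht}\quad\mbox{and}\quad\Prob(N(t)=1)\le e^{-ht}
\qquad\mbox{for all }t\ge0.$$
For every $J>0$ it satisfies
$$\frac1{e\mu}-1\ \le\ h\ \le\
\frac{2e}{\mu}\Bigl(\frac{\ell}{J}+9\sum_{1\le j<J}M_j(4e\mu)^j\Bigr).$$
\end{theo}

\noindent
An exact formula for $h$ is given in Lemma~\ref{lm:rate}. For example, the
$2\times2$ assignment problem has $h=1/2$ and
$\Prob(N(t)=1)=(1+t/2)e^{-t}=2-\rE(N(t))$. Both exponential bounds would be
equalities if the lengths of the members formed a Poisson process of intensity
$e^{hx}dx$, as the lowest energies do in Derrida's random energy model
\cite{D}. For assignments with $d\ge3$ we will find that $h$ is of order
$1/\mu$, so the gap between the best and the second best is of order $n^{1-d}$.

Borrowing a word from Zdeborov\'a and M\'ezard \cite{ZM}, we say that a
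sequence of symmetric families is {\em locked} if $\ell\to\infty$, $\mu\to0$
and there are constants $A$ and $0<\alpha\le1$ with
\begin{equation}\label{eq:locked}
M_j\,\mu^j\le\bigl(A\,(j/\ell)^\alpha\bigr)^j\qquad\mbox{for }1\le j\le\ell.
\end{equation}

\begin{theo}\label{th:locked}
For every locked sequence there is a constant $C$ such that
Theorem~\ref{th:count}, Corollary~\ref{co:freeze} and
Theorem~\ref{th:isolated} hold with $\ell$, $C$, $2C$ in place of $n$, $1000$,
$2000$, and with $\tau=o(\ell^\alpha)$ in place of $\tau=o(n)$.
\end{theo}

\noindent
This covers perfect matchings in complete $d$-uniform hypergraphs for $d\ge3$,
which is the other model of \cite{MMR2}, and $K_r$-factors in complete graphs
for $r\ge3$.

The closest rigorous results that we know of are those of Perkins and Xu
\cite{PX} and Abbe, Li and Sly \cite{ALS}, who showed that typical solutions
of the symmetric perceptron are isolated. Their proofs compare the model with
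a planted one, which is possible because the first moment gives its free
energy. We will not need to know the free energy. Instead we condition on the
optimum, as Dyer, Frieze and McDiarmid \cite{DFM} did for linear programs, and
use the fact that the conditional law is log-concave.

\section{Near-optimal members of a symmetric family}\label{sec:symmetric}
\noindent
Here we prove Theorem~\ref{th:symmetric}. We rely on three classical facts.
\begin{itemize}
\item Pr\'ekopa's theorem \cite{P}: if $f(x,y)$ is log-concave on
$\mathbb R^m\times\mathbb R^k$, then $\int f(x,y)\,dx$ is log-concave.
\item Harris's inequality \cite{H}: if $f$ is a nondecreasing and $g$ a
nonincreasing bounded function of independent variables, then
$\rE(fg)\le\rE(f)\rE(g)$.
\item Subadditivity of entropy \cite[Chapter 4]{BLM}, applied to the indicator
of an event $K$ of positive probability determined by the lengths:
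\begin{equation}\label{eq:entropy}
-\log\Prob(K)\le\sum_{u\in\cE}
\rE\bigl(-\log\Prob(K\mid\xi_v,\ v\ne u)\bigm|K\bigr).
\end{equation}
\end{itemize}

By symmetry, no element belongs to all members. For $u\in\cE$, let $F_u^+$ be
the shortest member containing $u$ and $F_u^-$ the shortest member avoiding
$u$. They are almost surely unique. Put
$$\theta_u=\xi(F_u^-)-\xi(F_u^+-u),\qquad D_u=|F_u^+-F_u^-|.$$
None of these objects depends on $\xi_u$, the law of $\theta_u$ has no atoms,
and $u\in F^*$ exactly when $\xi_u<\theta_u$. Such thresholds are familiar from
the isolation lemma \cite{MVV} and from the work of Beier and V\"ocking
\cite{BV} on the gap between the two best solutions.

Fix a member $F$. For real $t$ of either sign, let $K_t$ be the event
$$\xi(F)-\xi(F')\le t\quad\mbox{for all members }F'\ne F.$$
In particular $K_0$ is the event $F^*=F$, and $\Prob(K_0)=1/|\cF|$.

\begin{lemma}\label{lm:rate}
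For distinct members $F,F'$, the number
$$r(F,F')=\rE\bigl(e^{-\theta_u};\ \theta_u>0,\ F_u^+=F,\ F_u^-=F'\bigr)$$
is the same for all $u\in F-F'$. The two exponential bounds of
Theorem~\ref{th:symmetric} hold with
\begin{equation}\label{eq:h}
h=\sum_{F\ne F'}r(F,F')
=\sum_{u\in\cE}\rE\Bigl(\frac{e^{-\theta_u}}{D_u};\ \theta_u>0\Bigr),
\end{equation}
where the first sum is over ordered pairs.
\end{lemma}
\begin{proof}
Let $\varphi(t)=|\cF|\,\Prob(K_t)$. Summing over the members gives
$$\varphi(0)=1,\qquad\varphi(t)=\rE(N(t)),\qquad\varphi(-t)=\Prob(N(t)=1)
\qquad(t\ge0).$$
The inequalities defining $K_t$ are linear in $(\xi,t)$ and the lengths have a
log-concave density. By Pr\'ekopa's theorem $\log\varphi$ is concave, so it
lies below its tangent at the origin. It remains to show that
$\varphi'(0)=h$.

The linear forms $\lambda_{F'}=\xi(F)-\xi(F')$, $F'\ne F$, are pairwise
linearly independent. The probability that two of them lie in $[-|t|,|t|]$ is
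therefore $O(t^2)$ as $t\to0$. Outside this event, the symmetric difference of
$K_t$ and $K_0$ is the disjoint union, over $F'$, of the events that
$\lambda_{F'}$ lies between $0$ and $t$ while all the other forms are below
$-|t|$. Choose any $u\in F-F'$. With the same exception, the event belonging to
$F'$ says that $F_u^+=F$, that $F_u^-=F'$, and that $\xi_u-\theta_u$ lies
between $0$ and $t$. Integrating over $\xi_u$, we find that its probability is
$|t|\,r(F,F')+o(t)$.

Hence $r(F,F')$ does not depend on $u$, and $\varphi'(0)$ is the first sum in
(\ref{eq:h}). Averaging over $u\in F-F'$ gives the second sum.
\end{proof}

\noindent
Because of the denominator $D_u$, the rate is small when members that tie for
the optimum are far apart. To exclude ties with nearby members, we must first
know that $F^*$ has no small part which is unusually long, since such a part
would be easy to replace.

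We treat a more general conditioning, which will be needed in
Section~\ref{sec:locked}. A {\em weight for $F$} is a bounded log-concave
function $w\ge0$ of the lengths, with $\rE(w)>0$, which is nonincreasing in the
lengths in $F$, nondecreasing in the other lengths, and invariant under the
symmetries of $\cF$ that fix the set $F$. The indicator of $K_0$ is an example.
Let $\Prob_w$ be the law with density $w/\rE(w)$ relative to $\Prob$. Under
$\Prob_w$, all $\xi_u$ with $u\in F$ have the same density
$$\rho_w(x)=e^{-x}\,\rE(w\mid\xi_u=x)/\rE(w),$$
which is bounded and nonincreasing. Put $a_w=1/\rho_w(0+)$. The next lemma is
a version of an inequality of Bobkov and Nazarov \cite{BN} for unconditional
log-concave measures.

\begin{lemma}\label{lm:orthant}
Let $w$ be a weight for $F$. For all $y\in[0,\infty)^F$, all $S\subseteq F$ and
$0\le s<1/a_w$,
\begin{eqnarray}
\Prob_w(\xi_u\ge y_u\mbox{ for all }u\in F)&\le&
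\exp\bigl(-\textstyle\sum_u y_u/a_w\bigr),\label{eq:orthant}\\
\rE_w(e^{s\xi(S)})&\le&(1-sa_w)^{-|S|}.\label{eq:mgf}
\end{eqnarray}
Moreover, $a_w/2\le\rE_w(\xi_u)\le a_w$ for $u\in F$.
\end{lemma}
\begin{proof}
Call the left-hand side of (\ref{eq:orthant}) $R(y)$. It is log-concave by
Pr\'ekopa's theorem, and $R(0)=1$. Thus
$\log R(y)\le\eps^{-1}\log R(\eps y)$ for $0<\eps\le1$. As $w$ is bounded, two
of the events $\xi_u<\eps y_u$ occur together with probability $O(\eps^2)$, so
$$R(\eps y)=1-\eps\sum_u y_u/a_w+o(\eps).$$
Letting $\eps\to0$ proves (\ref{eq:orthant}).

Let $\nu_s$ be the measure on $[0,\infty)$ consisting of a unit atom at 0 and
the density $se^{sy}$. Then $e^{sx}=\nu_s([0,x])$ and
$\int e^{-y/a_w}d\nu_s(y)=1/(1-sa_w)$. We obtain (\ref{eq:mgf}) by integrating
(\ref{eq:orthant}) against $\nu_s$ in each variable $y_u$ with $u\in S$, the
others being zero. The upper bound on the mean also follows from
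(\ref{eq:orthant}), and the lower bound holds because $\rho_w\le1/a_w$.
\end{proof}

\noindent
When $w$ is the indicator of $K_0$ we write simply $\rho$ and $a$. In this case
$$\rho(x)=|\cF|\,e^{-x}\,\Prob(\theta_u>x,\ F_u^+=F).$$
Put $x=0$ and sum over all pairs $(F,u)$ with $u\in F$. This gives the first of
the identities
\begin{equation}\label{eq:sums}
\sum_{u\in\cE}\Prob(\theta_u>0)=\frac{\ell}{a},\qquad
\sum_{u\in\cE}\rE(1-e^{-\theta_u};\ \theta_u>0)=\ell,
\end{equation}
and the second one says that $F^*$ has $\ell$ elements. It turns out that the
size of the family determines $a$ up to a constant factor.

\begin{lemma}\label{lm:scale}
We have $\mu/(2e)\le a\le e\mu$.
\end{lemma}
\begin{proof}
Apply (\ref{eq:entropy}) to $K_0$. On $K_0$, the conditional probability in the
term for $u$ is $e^{-\max(\theta_u,0)}$ if $u\notin F$ and $1-e^{-\theta_u}$ if
$u\in F$. By symmetry, the terms with $u\notin F$ add up to
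$$\sum_{u\in\cE}\rE(\theta_u;\ \theta_u>0,\ u\notin F^*)
=\sum_{u\in\cE}\rE(\theta_ue^{-\theta_u};\ \theta_u>0)\le\ell,$$
where we used $xe^{-x}\le1-e^{-x}$ and (\ref{eq:sums}).

For $u\in F$, let $V=1-e^{-\xi_u}$. Given $K_0$ and the other lengths, $V$ is
uniform on $(0,1-e^{-\theta_u})$. The term for $u$ is therefore
$-1-\rE(\log V\mid K_0)$. Altogether
$\log|\cF|\le-\ell\,\rE(\log V\mid K_0)$, that is,
$\rE(\log V\mid K_0)\le\log\mu$. On the other hand, the density of $V$ given
$K_0$ at the point $1-e^{-x}$ is $e^x\rho(x)\le1/a$. Hence
$$\rE(\log V\mid K_0)\ge\frac1a\int_0^a\log v\,dv=\log a-1,$$
and $a\le e\mu$.

For the lower bound, recall that a sum of $j$ independent Exp(1) variables is
at most $z$ with probability at most $z^j/j!$. So
$\Prob(L\le z)\le|\cF|z^\ell/\ell!\le(ez/(\ell\mu))^\ell$, which gives
$\rE(L)\ge\ell\mu/(2e)$. But $L$ has the law of $\xi(F)$ given $K_0$, so
$\rE(L)\le\ell a$ by Lemma~\ref{lm:orthant}.
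\end{proof}

\noindent
Since $e<3$, the last two lemmas and Chernoff's bound give
\begin{equation}\label{eq:L}
\rE(L)\le e\ell\mu,\qquad\Prob(L>3\ell\mu)\le e^{-c_0\ell}
\end{equation}
for an absolute constant $c_0>0$. They also show that the longest element of
$F^*$ has expected length at most $e\mu(1+\log\ell)$. (For assignments and
hypergraph matchings these orders of magnitude are known from \cite{FKNP} and
\cite{JKV}, whose results we thus do not need to assume.)

We can now bound the rate of ties between two given members.

\begin{lemma}\label{lm:tie}
If $F$ and $F'$ are at distance $j\ge1$, then
$|\cF|\,r(F,F')\le 9(4a)^j/a$.
\end{lemma}
\begin{proof}
Let $S=F-F'$ and fix $u\in S$. First we extend (\ref{eq:orthant}) to the case
where $\xi_u$ has a prescribed value. For $y\in[0,\infty)^F$, put
$$Q(y)=|\cF|\,e^{-y_u}\,
\Prob(\theta_u>y_u,\ F_u^+=F,\ \xi_v\ge y_v\mbox{ for all }v\in F-u).$$
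The first two conditions say that $F$ is optimal when $\xi_u$ is set to $y_u$.
All the conditions are thus linear inequalities in $(\xi,y)$, and $Q$ is
log-concave. With ${\bf 1}_u$ denoting the unit vector at $u$, we have
$Q(x{\bf 1}_u)=\rho(x)\ge a\rho(x)^2$. Hence, for $x\ge0$,
$$Q\bigl((y+x{\bf 1}_u)/2\bigr)\ge\sqrt{Q(y)\rho(x)}\ge\sqrt{aQ(y)}\,\rho(x).$$
The integral of the left-hand side over $x\ge0$ is
$2\,\Prob(\xi_v\ge y_v/2\mbox{ for all }v\in F\mid K_0)$, and that of $\rho$ is
1. By (\ref{eq:orthant}),
\begin{equation}\label{eq:Q}
Q(y)\le\frac4a\exp\bigl(-\textstyle\sum_{v\in F}y_v/a\bigr).
\end{equation}
For integers $i\ge0$, let $B_i$ be the event that $\theta_u>ia$ and $F_u^+=F$.
Integrating (\ref{eq:Q}) as in the proof of (\ref{eq:mgf}), with $y_u=ia$ and
$s=1/(2a)$, we get
\begin{equation}\label{eq:Bi}
|\cF|\,e^{-ia}\,\rE\bigl(e^{\xi(S-u)/(2a)};\ B_i\bigr)
\le\frac4a\,e^{-i}\,2^{j-1}.
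\end{equation}

Next we split the expectation defining $r(F,F')$ into the parts where
$ia<\theta_u\le(i+1)a$. On the $i$th part, $B_i$ occurs and
$$\xi(F'-F)=\xi(S-u)+\theta_u\le z_i:=\xi(S-u)+(i+1)a.$$
Condition on the lengths in $F$. In the remaining lengths, $B_i$ is an
increasing event and $\xi(F'-F)\le z_i$ is a decreasing event. The latter has
probability at most $z_i^j/j!\le(2a)^je^{z_i/(2a)}$. Harris's inequality and
(\ref{eq:Bi}) now give
\begin{eqnarray*}
|\cF|\,r(F,F')&\le&
\sum_{i\ge0}|\cF|\,e^{-ia}(2a)^j\,\rE\bigl(e^{z_i/(2a)};\ B_i\bigr)\\
&\le&\frac{2(4a)^j}{a}\sum_{i\ge0}e^{(1-i)/2}\ \le\ \frac{9(4a)^j}{a},
\end{eqnarray*}
as the last sum is less than $4.2$.
\end{proof}

We return to (\ref{eq:h}). By (\ref{eq:sums}), the pairs at distance at least
$J$ contribute
$$\sum_{u\in\cE}\rE\Bigl(\frac{e^{-\theta_u}}{D_u};\ \theta_u>0,\ D_u\ge J\Bigr)
\le\frac{\ell}{aJ}.$$
By Lemma~\ref{lm:tie}, the pairs at distance $j<J$ contribute at most
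$9M_j(4a)^j/a$. In the other direction, $D_u\le\ell$ and (\ref{eq:sums}) give
$h\ge1/a-1$. Inserting the bounds of Lemma~\ref{lm:scale} finishes the proof of
Theorem~\ref{th:symmetric}.

\subsection{A lower bound on the number of near-optimal members}
The converse part of Theorem~\ref{th:count} holds for all symmetric families.
The reason is that lengthening a few random elements changes $L$ very little,
although it spoils any given member.

\begin{propo}\label{pr:lower}
If $0<\tau\le\ell$ and $\eps\ge\mu$, then
$$\Prob(N(\tau\mu)\le e^{\eps\tau})\le33\eps+e^{-\eps\tau}.$$
\end{propo}
\begin{proof}
We may assume that $\eps\le1/12$, so that $p=6\eps\tau/\ell\le1/2$. Write
$\xi_u=\min(\xi'_u,\xi''_u)$ with independent exponential variables of rates
$1-p$ and $p$. Let $L'\ge L$ be the minimal length with respect to $\xi'$. It is
distributed as $L/(1-p)$, so (\ref{eq:L}) gives
$\rE(L'-L)\le2pe\ell\mu\le33\eps\tau\mu$. Therefore
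$\Prob(L'>L+\tau\mu)\le33\eps$.

Given $\xi$, the increments $\xi'_u-\xi_u$ are independent. Each is zero with
probability $1-p$, and otherwise exponential of rate $1-p$. For any member $F$,
Markov's inequality applied to $e^{\xi(F)-\xi'(F)}$ yields
$$\Prob(\xi'(F)-\xi(F)\le\tau\mu\mid\xi)\le e^{\tau\mu}(1-p/2)^\ell
\le e^{-2\eps\tau}.$$
If $L'\le L+\tau\mu$, then this event occurs for one of the members counted by
$N(\tau\mu)$, namely the optimum for $\xi'$. So the probability that
$L'\le L+\tau\mu$ and $N(\tau\mu)\le e^{\eps\tau}$ is at most $e^{-\eps\tau}$.
\end{proof}

\section{Freezing and isolation in a locked family}\label{sec:locked}
\noindent
We now assume (\ref{eq:locked}) and prove Theorem~\ref{th:locked}. Choose
$\gamma>0$ with $4eA\gamma^\alpha\le1/2$ and take $J=\gamma\ell$ in
Theorem~\ref{th:symmetric}. The $j$th term of the sum is at most $2^{-j}$, so
\begin{equation}\label{eq:count}
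\rE(N(\tau\mu))\le e^{C\tau}\quad\mbox{with}\quad C=2e(9+1/\gamma).
\end{equation}
Together with Proposition~\ref{pr:lower}, this is the counting statement.

To pass to the Gibbs measure, put $x_F=(\xi(F)-L)/\mu$. Since $Z_\beta\ge1$,
$$\log Z_\beta\ \le\ H_\beta=\log Z_\beta+\sum_F\beta x_FG_\beta(F)
\ \le\ \sum_F(1+\beta x_F)e^{-\beta x_F}-1.$$
We have $e^{-\beta x}=\int_x^\infty\beta e^{-\beta\tau}d\tau$ and
$(1+\beta x)e^{-\beta x}=\int_x^\infty\beta^2\tau e^{-\beta\tau}d\tau$. Summing
over $F$ and using (\ref{eq:count}), we obtain for $\beta>C$
$$\rE(Z_\beta)\le\frac{\beta}{\beta-C},\qquad
\rE(H_\beta)\le\Bigl(\frac{\beta}{\beta-C}\Bigr)^2-1.$$
For $\beta\ge2C$ these bounds are at most 2 and 3. For $\beta\le1/200$, use
Proposition~\ref{pr:lower} with $\eps=1/100$ and $\tau=\ell$. Far enough along
the sequence, $Z_\beta\ge e^{-\beta\ell}N(\ell\mu)\ge e^{\ell/200}$ with
probability at least $1/2$, whence $\rE(\log Z_\beta)\ge\ell/400$. This proves
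the statements of Corollary~\ref{co:freeze}.

The three isolation statements come from one lemma, applied to three different
weights.

\begin{lemma}\label{lm:isolated}
For every $B>0$ there are $\delta,C_1>0$, depending only on $A,\alpha,B$, with
the following property. If $w$ is a weight for $F$ that vanishes when
$\xi(F)>B\ell\mu$, then for all $\tau\ge0$
$$\Prob_w(F\mbox{ is not $(\delta,\tau)$-isolated})
\le C_1(1+\tau)\ell^{-\alpha}.$$
\end{lemma}
\begin{proof}
By symmetry $\rE_w(\xi_u)\le B\mu$ for $u\in F$, so $a_w\le2B\mu$ by
Lemma~\ref{lm:orthant}. Let $F'$ be at distance $j\ge1$ from $F$. Put
$z=\xi(F-F')+\tau\mu$ and $\lambda=(4B+\tau/j)\mu$. Given the lengths in $F$,
the weight is nondecreasing and the event $\xi(F'-F)\le z$ is decreasing. By
Harris's inequality and (\ref{eq:mgf}),
$$\Prob_w(\xi(F')\le\xi(F)+\tau\mu)\le\rE_w(z^j/j!)
\le\lambda^j\,\rE_w(e^{z/\lambda})\le(2e\lambda)^j.$$
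By (\ref{eq:locked}), and since $\alpha\le1$, the probability in the lemma is
at most $\sum_{1\le j\le\delta\ell}b_j^{\,j}$, where
$$b_j=2eA\bigl(4B(j/\ell)^\alpha+\tau\ell^{-\alpha}\bigr).$$
Choose $\delta$ so that $8eAB\delta^\alpha\le1/4$. We may assume that
$2eA\tau\ell^{-\alpha}\le1/4$, since otherwise the claim holds with $C_1=8eA$.
Then $b_j\le1/2$ for $j\le\delta\ell$, and so
$b_j^{\,j}\le2^{1-j}\cdot2eA(4Bj+\tau)\ell^{-\alpha}$. Now sum over $j$.
\end{proof}

\noindent
For (a) and (b), let $0\le t\le\ell\mu$ and let $w$ be the indicator of
$K_t\cap\{\xi(F)\le4\ell\mu\}$. It is a weight for $F$, and
$|\cF|\,\rE(w)\le\rE(N(t))$. If $L\le3\ell\mu$, then every member counted by
$N(t)$ has length at most $4\ell\mu$. By (\ref{eq:L}), (\ref{eq:count}) and the
lemma with $B=4$, the probability that some member counted by $N(t)$ fails to be
$(\delta,\tau)$-isolated is at most
$$e^{-c_0\ell}+C_1(1+\tau)\ell^{-\alpha}e^{Ct/\mu}.$$
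Taking $t=0$ and $\tau=o(\ell^\alpha)$ gives (a). Taking $t=\tau\mu$ and
$\tau=c\log\ell$, where $c=\alpha/(2C)$, gives (b).

For (c), observe that
$$1/G_\beta(F)=\sum_{F'}\exp\bigl(\beta(\xi(F)-\xi(F'))/\mu\bigr)$$
is log-convex, nondecreasing in the lengths in $F$ and nonincreasing in the
others. So the product $w$ of $G_\beta(F)$ and the indicator of
$\xi(F)\le B\ell\mu$ is a weight for $F$, and $|\cF|\,\rE(w)\le1$. By the lemma,
a member drawn from $G_\beta$ has probability $o(1)$ of being of length at most
$B\ell\mu$ without being $(\delta,\tau)$-isolated. The probability that it is
longer than $B\ell\mu$ while $L\le3\ell\mu$ is at most
$$e^{3\beta\ell}\,e^{-\beta B\ell/2}\,|\cF|\,
\rE\bigl(e^{-\beta\xi(F)/(2\mu)}\bigr)
\le\Bigl(\frac2\beta\,e^{3\beta-\beta B/2}\Bigr)^\ell.$$
This tends to zero if $B$ is large enough in terms of $\beta$, and we let
$\delta_\beta$ be the corresponding $\delta$. In view of (\ref{eq:L}), the proof
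of Theorem~\ref{th:locked} is complete.

\subsection{Special cases}
Assignments form a symmetric family, since each coordinate can be permuted
separately. Here $\ell=n$ and $\mu\le(e/n)^{d-1}$. An assignment at distance $j$
from $F$ is obtained by removing $j$ entries and reassigning their coordinates.
Hence
$$M_j\le\binom nj(j!)^{d-1}\le(nj^{d-2})^j,\qquad
M_j\,\mu^j\le\bigl(e^{d-1}(j/n)^{d-2}\bigr)^j.$$
For fixed $d\ge3$ the sequence is therefore locked with $\alpha=1$, which proves
Theorem~\ref{th:isolated}. For $j<n/161$ and any $d\ge3$ we get
$$M_j(4e\mu)^j\le\bigl(4e^2(e/161)^{d-2}\bigr)^j\le2^{-j}.$$
So (\ref{eq:count}) holds for all $n\ge2$ with $C=2e(9+161)<1000$. This gives the
constants in Theorem~\ref{th:count} and Corollary~\ref{co:freeze}.

The complete $d$-uniform hypergraph on $dn$ vertices has
$m(n)=(dn)!/(n!\,d!^n)$ perfect matchings, and $m(n)^{1/n}$ is of order
$n^{d-1}$. Since $M_j\le\binom njm(j)$, this sequence too is locked with
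$\alpha=1$ when $d\ge3$.

Finally, fix $r\ge3$ and let $\cF$ consist of the edge sets of the $K_r$-factors
of the complete graph on $rn$ vertices. This family is symmetric,
$\ell=\binom r2n$, and $\mu$ is of order $n^{-2/r}$. Suppose that $F'$ is at
distance $j$ from $F$ and cuts $s$ of the cliques of $F$ into a total of $b$
pieces. A clique cut into $i\ge2$ pieces loses at least $r-1$ edges, and also at
least $(i-1)r/2$ edges. Thus $s\le j/(r-1)$ and $b-s\le2j/r$. The cliques can be
chosen in at most $(en/s)^s$ ways and cut in at most $r^{rs}$ ways, and the
pieces can be regrouped in at most $s^b/s!\le e^ss^{2j/r}$ ways. For a constant
$A_r$, it follows that
$$M_j\,\mu^j\le A_r^{\,j}\sum_{1\le s\le\min(n,\,j/(r-1))}(s/n)^{2j/r-s}.$$
This is a bound of the form (\ref{eq:locked}) with $\alpha=2/r-1/(r-1)>0$.

\section{Conclusion}
\noindent
We have shown that random assignments in dimension $d\ge3$ have bounded entropy
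at low temperature, and that typical assignments are isolated at every
temperature. The dimension enters only through the factor $(j/n)^{d-2}$ in the
count of nearby assignments. This factor disappears for $d=2$, in agreement with
Aldous's theorem.

The quantitative part of the prediction in \cite{MMR1,MMR2} is not proved here.
We determine neither the limit of $n\,\rE(L)$ for $d=3$ nor the exact freezing
temperature, and our numerical constants are crude.

Nor do we show that the two bounds in Theorem~\ref{th:symmetric} are asymptotic
equalities, as they would be in a random energy model. That would need more than
symmetry and locking. Indeed, consider two disjoint copies of a locked family,
and form all unions of a member of the first with a member of the second. The new
family is again locked and its rate is $2h$. But the distribution of its
near-optimal members is a convolution, so it has $\rE(N(t))\le(1+ht)e^{ht}$,
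which is smaller than $e^{2ht}$.

\end{document}
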